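# Global regularity and large-data Landau damping for the Vlasov–Poisson system in a stochastic electric field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson and Vlasov–Poisson–Fokker–Planck systems on the torus, driven by a white-in-time electric field. In dimensions $d\le3$ we prove that strong solutions of any size are global. For the collisionless system in dimension one we determine the long-time behaviour of all these solutions. Under any nonzero homogeneous forcing with zero spatial mean, the self-consistent field tends to zero almost surely, and the distribution approaches a Maxwellian whose temperature grows linearly. In time-averaged mean square, the field and the density fluctuation decay at exactly the rate $t^{-3/4}$. No smallness or stability condition is needed, and the interaction may be repulsive or attractive.

## 1. Introduction

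Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized Lebesgue measure. On $\mathbb T^d\times\mathbb R^d$ consider

$$
\begin{aligned}
&df+(v\cdot\nabla_xf+E\cdot\nabla_vf)\,dt+\nabla_vf\circ dW=\nu\,\mathrm{div}_v(\nabla_vf+vf)\,dt,\\
&E=\pm\nabla(-\Delta)^{-1}(\rho-1),\qquad \rho=\int f\,dv .
\end{aligned}\tag{1.1}
$$

Here $\nu\ge0$ and $W(t,x)=\sum_j\sigma_je_j(x)\beta_j(t)$. The $e_j$ are real vector-valued Fourier modes with wave vectors $k_j\ne0$, and the $\beta_j$ are independent Brownian motions. All particles feel the same noise, so when $\nu=0$ every $L^p$ norm of $f$ is conserved. Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and

$$\|f\|_{H^n_m}^2=\sum_{|\alpha|\le n}\iint|\partial_{x,v}^\alpha f|^2\langle v\rangle^m\,dx\,dv .$$

### Previous results

Bedrossian and Papathanasiou [1] proved local well-posedness and left global existence for future work. We use the following case of their theorem. The sign in (1.1) is immaterial for it, as one sees by replacing $f$ with $-f$.

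**Local theory [1].** *Let $d\le3$, let $n\ge4$ and $m\ge5$ be integers, and assume*

$$\sum_j|k_j|^{2(n+5)}\sigma_j^2<\infty.\tag{1.2}$$

*For every $\mathcal F_0$-measurable $f_0\in H^n_m$ there is a unique maximal pathwise solution $f\in C([0,t_{\max});H^n_m)$. On $\{t_{\max}<\infty\}$ one has $\sup_{t<t_{\max}}\|f(t)\|_{H^3_4}=\infty$.*

Flandoli and Luo [2] constructed global weak solutions for $d=3$, $\nu=0$, without uniqueness. Deterministic global regularity is classical [3–7]; see [8, 9] for recent work with external magnetic and gyroscopic forces.

Without noise, nonlinear Landau damping on the torus is known for small, very smooth perturbations of stable homogeneous equilibria [10, 11]. It is false for general data, because there are undamped BGK waves, even arbitrarily close to such equilibria in low Sobolev norms [12].

With noise, the one-dimensional problem is a standard model of plasma turbulence and stochastic heating [13, 14]. Those works omit the self-consistent field. The ensemble mean of $f$ then obeys a heat equation, and fluctuations are injected at the rate $t^{-3/2}$ [14]. For the nonlinear equation, velocity diffusion was derived in [2] on finite time intervals, in a limit where the correlation length of the noise vanishes. I know of no earlier result on the behaviour of (1.1) as $t\to\infty$.

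### New results

**Theorem A (global regularity).** *Let $d\le3$, $\nu\ge0$, $n\ge4$ and $m\ge16$, and assume (1.2). Let $f_0\in H^n_m$ be an $\mathcal F_0$-measurable probability density. Then, for either sign in (1.1), $t_{\max}=\infty$ almost surely.*

Now let $d=1$ and $\nu=0$, and take statistically homogeneous noise satisfying (1.2):

$$W=\sum_{l\ge1}\sigma_l\big(\cos(lx)\beta_l+\sin(lx)\tilde\beta_l\big),\qquad \kappa:=\sum_{l\ge1}\sigma_l^2>0.\tag{1.3}$$

A single, arbitrarily weak wavenumber is allowed. Let $\Delta(t)$ be the supremum distance between the distribution functions of the velocity marginal of $f(t)$ and of the Gaussian $N(0,\kappa t)$.

**Theorem B (damping and heating for all data).** *Let $d=1$ and $\nu=0$, take either sign, and assume (1.3). Let $f_0$ be any deterministic datum as in Theorem A, and let $A\ge\|f_0\|_\infty+\iint|v|f_0$.*

*(i) For all $T\ge1$,*

$$\mathbb E\int_T^\infty\|E(t)\|_{L^\infty}^2\,dt\ \asymp\ \mathbb E\int_T^\infty\|\rho(t)-1\|_{L^2}^2\,dt\ \asymp\ T^{-1/2}.$$

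*(ii) There is a random variable $Z$ with finite moments of all orders such that, almost surely,*

$$\|E(t)\|_{L^\infty}\le Z\,t^{-1/100},\qquad \Delta(t)\le Z\,t^{-1/50}\qquad\text{for all }t\ge1 .$$

*(iii) Almost surely, as $t\to\infty$,*

$$\sqrt t\,f(t,x,\sqrt t\,u)\,dx\,du\ \rightharpoonup\ (2\pi\kappa)^{-1/2}e^{-u^2/2\kappa}\,dx\,du .$$

*The constants in (i), and the bounds on the moments of $Z$, depend only on $A$ and $(\sigma_l)$.*

Thus arbitrarily weak noise destroys every BGK wave and every self-gravitating cluster in this class. The heating law holds for almost every realization, not only for the ensemble mean. Some bound on the concentration of $f_0$ is necessary, since a point charge remains a point charge.

The rate in (i) is sharp; the exponents in (ii) are not optimized. I do not treat magnetic noise, and the analogue of Theorem B for $d=2,3$ remains open.

### Method

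For Theorem A, a change of velocity variable removes the stochastic integral. A Pfaffelmoser–Schaeffer decomposition [3, 4] can then be applied path by path.

Theorem B has two stages. In Section 3, a normal form based on energy conservation shows that the self-consistent field cannot stop the noise from separating velocities. This gives (ii) and (iii) with no smallness assumption. In Section 4 we construct a Lyapunov functional equivalent to $\|f\|_{H^{-1/2}}^2$. Its dissipation controls $\|\rho-1\|_{L^2}^2$ and absorbs the nonlinearity once $E$ is small. The use of negative Sobolev norms and of moment Lyapunov eigenfunctions is inspired by work on fluids and passive scalars [15, 16].

## 2. Proof of Theorem A

Fix $T<\infty$. In this section constants may depend on $T$, $\nu$, $f_0$ and the realization of $W\in C([0,T];C^2)$. They are uniform for $t<T\wedge t_{\max}$.

Put $M_a(t)=\iint\langle v\rangle^af$ and $q=25/4$. Sobolev embedding and the Cauchy–Schwarz inequality give $f_0\lesssim\langle v\rangle^{-8}$ and $M_q(0)<\infty$.

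### Step 1. Pathwise characteristics

Let $\tilde f(t,x,u)=f(t,x,u+W(t,x))$. Test (1.1) against $\varphi(x,v-W(t,x))$ and use the Stratonovich product rule. The stochastic integrals cancel, and with $v=u+W$ we get

$$\partial_t\tilde f+v\cdot\nabla_x\tilde f+\big(E-(v\cdot\nabla)W\big)\cdot\nabla_u\tilde f=\nu\,\mathrm{div}_u(\nabla_u\tilde f+v\tilde f).$$

Fix the realization and regard $E$ as given. On compact subintervals of $[0,t_{\max})$ this is a linear Fokker–Planck equation. Its drift is locally Lipschitz, grows at most linearly, and has divergence $-d\nu$. Solutions bounded in $L^1\cap L^2$ are unique, by the usual commutator argument [17].

Hence $f(t)$ is the density of $(X_t,V_t)$, where

$$\dot X=V,\qquad V=u+W(t,X)+\sqrt{2\nu}\,B_t,\qquad \dot u=E(t,X)-\nu V-(V\cdot\nabla)W(t,X).\tag{2.1}$$

Here $(X_0,V_0)$ has density $f_0$ and $B$ is an independent Brownian motion. Both live on an auxiliary probability space, with probability $\mathbb P'$ and expectation $\mathbb E'$.

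For fixed $B$, the map $\Phi_t:(X_0,V_0)\mapsto(X_t,V_t)$ has Jacobian $e^{-d\nu t}$. Therefore

$$f(t)=e^{d\nu t}\,\mathbb E'[f_0\circ\Phi_t^{-1}],\qquad 0\le f\le e^{d\nu T}\|f_0\|_\infty.\tag{2.2}$$

Set

$$N=1+\sup_{t\le T}\|W(t)\|_\infty+\sqrt{2\nu}\sup_{t\le T}|B_t|,\qquad J_t=\int_0^t|E(s,X_s)|\,ds .$$

Under $\mathbb P'$, $N$ has Gaussian tails. Grönwall's inequality in (2.1) gives

$$\sup_{s\le t}\langle V_s\rangle\lesssim|V_0|+N+J_t.\tag{2.3}$$

### Step 2. Energy

Since $f$ is bounded, we have the standard estimate

$$\|\rho\|_{L^{(a+d)/d}}\lesssim M_a^{d/(a+d)}.\tag{2.4}$$

In particular $\|E\|_2^2\lesssim\|\rho\|_{6/5}^2\le\|\rho\|_{5/3}^{5/6}\lesssim M_2^{1/2}$. So the energy $H=\frac12\iint|v|^2f\mp\frac12\|E\|_2^2$ satisfies $H+C\ge M_2/4$, with $C$ being $\mathcal F_0$-measurable. Itô's formula gives

$$dH\le\Big(\nu d+\tfrac12\sum_j\sigma_j^2\|e_j\|_\infty^2\Big)dt+d(\text{local martingale}).$$

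The maximal inequality for nonnegative local supermartingales shows that, almost surely, $M_2\lesssim1$ on $[0,T\wedge t_{\max})$.

### Step 3. Higher moments

Fix $t_*<T\wedge t_{\max}$ and define $P\in[1,\infty)$ by $P^{q-2}=\sup_{t\le t_*}M_q(t)$. By interpolation, $M_a\lesssim P^{a-2}$ on $[0,t_*]$ for $2\le a\le q$. We claim that every trajectory satisfies

$$J_{t_*}\lesssim P^{\frac23+\frac1{200}}+|V_0|+N^3.\tag{2.5}$$

For $d=1$ the field is bounded. For $d=2$ we have $\|E\|_\infty\lesssim\|\rho\|_{5/2}\lesssim P^{2/5}$. So let $d=3$.

The kernel of $\rho\mapsto E$ is $O(|x|^{-2})$, where $|x|$ is the distance to $0$ in $\mathbb T^3$. For $1\le a<3<b\le\infty$ and $R>0$, Hölder's inequality gives

$$\big\||x|^{-2}*h\big\|_\infty\lesssim R^{1-3/a}\|h\|_a+R^{1-3/b}\|h\|_b.\tag{2.6}$$

Take $a=5/3$, $b=(q+3)/3$ and $R=P^{-5/3}$. By (2.4),

$$\|E\|_\infty\lesssim P^{4/3}.\tag{2.7}$$

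Put $Q=P^{1/2}$. If $N>Q$ or $|V_0|>P^{4/3}$, then (2.5) follows from (2.7). Fix a trajectory for which neither holds. By (2.3), it has $|V|\lesssim P^{4/3}$ on $[0,t_*]$.

Let $(X',V',N')$ denote a random trajectory, and set $r=X-X'$ and $w=V-V'$. Then $|E(t,X_t)|\lesssim\mathbb E'|r_t|^{-2}$.

Divide $[0,t_*]$ into $O(1/\delta)$ intervals of length at most $\delta=\delta_0P^{-5/6}$. Suppose $N'\le Q$ and that $s,t$ lie in the same interval. Then (2.1), (2.7) and Grönwall's inequality give

$$|V_t-V_s|\lesssim Q,\qquad |V'_t-V'_s|\lesssim Q+\delta|V'_s| .$$

Also $|V'_s|\le|w_s|+CP^{4/3}$. So for a small constant $\delta_0$,

$$|V_t-V_s|+|V_t'-V_s'|\le C_1Q+\tfrac18\min(|V_s'|,|w_s|).\tag{2.8}$$

Let $\varepsilon(v)=\varepsilon_0\langle v\rangle^{-3-1/100}$. We split $\int_0^{t_*}\mathbb E'|r_t|^{-2}dt$ into four parts.

*(a) $N'>Q$.* The corresponding spatial density is at most $\rho$ and has mass $O(e^{-cP})$. Apply (2.6) with $a=1$, $b=(q+3)/3$ and $R=e^{-cP/4}$. The contribution is $O(1)$.

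*(b) $\min(|V_t'|,|w_t|)\le8C_1Q$.* The corresponding spatial density is $O(Q^3)$ in $L^\infty$ and $O(1)$ in $L^{5/3}$. By (2.6) with $R=Q^{-5/3}$, the contribution is $O(Q^{4/3})=O(P^{2/3})$.

*(c) $|r_t|\le\varepsilon(V_t')$.* Since $f$ is bounded, the contribution is $\lesssim\int\varepsilon(v)\,dv\lesssim\varepsilon_0$.

*(d) The rest.* Fix the primed trajectory. Let $I$ be an interval of the partition, with left endpoint $t_I$, that contains a time $s$ of type (d). By (2.8), throughout $I$ we have $|w_t-w_s|\le|w_s|/4$ and $\varepsilon(V_t')\asymp\varepsilon_I:=\varepsilon(V'_{t_I})$.

During $I$, the lift of $r$ to $\mathbb R^3$ therefore meets $O(1+\delta|w_s|)$ period cells. Its component along $w_s$ increases at speed at least $3|w_s|/4$. Each cell contributes at most

$$C\int_{\mathbb R}\frac{dy}{|w_s|(\varepsilon_I^2+y^2)}\lesssim\frac1{\varepsilon_I|w_s|}.$$

So $I$ contributes $O(\varepsilon_I^{-1}(\delta+Q^{-1}))$. Taking $\mathbb E'$ and summing over $I$, we bound part (d) by

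$$C\varepsilon_0^{-1}P^{1+\frac1{100}}\Big(1+\frac1{Q\delta}\Big)\lesssim\varepsilon_0^{-1}P^{\frac43+\frac1{100}}.$$

The choice $\varepsilon_0=P^{2/3+1/200}$ proves (2.5).

Now raise (2.3) to the power $q$ and take $\mathbb E'$. This gives $P^{q-2}\lesssim P^{q(2/3+1/200)}$. The exponent on the left is $4.25$, and the one on the right is less than $4.2$. Hence $P\lesssim1$, uniformly in $t_*$.

It follows that $E$ is bounded, so (2.3) gives $\langle V_t\rangle\lesssim N\langle V_0\rangle$. By (2.2),

$$f(t,x,v)\lesssim\langle v\rangle^{-8},\qquad\|\rho(t)\|_\infty\lesssim1.\tag{2.9}$$

### Step 4. Derivatives

Let $Y_j=\|f\|^2_{H^j_4}$ for $j=2,3$. Then $\|\rho\|_{H^j}^2\lesssim Y_j$. The energy estimate for the linear and noise terms [1, proof of Lemma 3.1] states that

$$dY_j\le\big(CY_j+2|(E\cdot\nabla_vf,f)_{H^j_4}|\big)dt+d\mathcal M_j,\qquad d[\mathcal M_j]\le CY_j^2\,dt,\tag{2.10}$$

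where $\mathcal M_j$ is a local martingale and $C$ is deterministic.

In the inner product, the terms with at most one derivative on $E$ are $O(\|E\|_{W^{1,\infty}}Y_j)$. For the top-order term this follows by integrating by parts in $v$.

For the other terms, integrate by parts in $v$ at fixed $x$ and use (2.9):

$$\|\langle v\rangle^2\nabla_vf\|_{L^4_xL^2_v}^4\lesssim\|\langle v\rangle^2f\|_{L^\infty_xL^2_v}^2\,Y_2\lesssim Y_2 .$$

Elliptic regularity and the Gagliardo–Nirenberg and Sobolev inequalities give

$$\|\nabla^2E\|_4\lesssim\|\rho\|_\infty^{1/2}\|\rho\|_{H^2}^{1/2}\lesssim Y_2^{1/4},\qquad\|\nabla^2E\|_\infty+\|\nabla^3E\|_4\lesssim Y_3^{1/2}.$$

We also have the usual logarithmic bound $\|\nabla E\|_\infty\lesssim(1+\|\rho\|_\infty)\log(e+\|\rho\|_{H^2})$. Thus the drift in (2.10) is at most $CY_2\log(e+Y_2)$ for $j=2$, and at most $C(1+Y_2^{1/2})Y_3$ for $j=3$.

Apply Itô's formula to $\log(e+Y_j)$. Its martingale part has quadratic variation at most $CT$, so it is almost surely bounded on $[0,T\wedge t_{\max})$. Pathwise Grönwall estimates now bound first $Y_2$ and then $Y_3$. The continuation criterion gives $t_{\max}>T$ almost surely. ∎

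## 3. Almost sure damping and heating

From now on we are in the setting of Theorem B. Constants are deterministic. They depend only on $A$, on $(\sigma_l)$, and on the exponent $p\in[2,\infty)$ in $\|\cdot\|_{(p)}:=\|\cdot\|_{L^p(\Omega)}$.

By (2.1), $f$ is transported by the measure-preserving flow

$$dX=V\,dt,\qquad dV=E(t,X)\,dt+W(dt,X).$$

The Itô and Stratonovich forms agree because $X$ is $C^1$. We have $0\le f\le A$ and $\|f\|_2^2\le A$. Moreover $E=-U'*\rho$, where $U=\mp\sum_{k\ne0}k^{-2}e^{ikx}$ is even and Lipschitz. In particular $\|E\|_\infty\lesssim1$.

Write

$$\hat f(t;k,\eta)=\iint e^{i(kx+\eta v)}f\,dx\,dv,\qquad\langle\!\langle a\rangle\!\rangle=\int a\;f(t,x,v)f(t,x',v')\,dx\,dv\,dx'dv',$$

and set $r=x-x'$, $w=v-v'$. Along a pair of characteristics, $dr=w\,dt$, the drift of $w$ is bounded, and

$$d[w]=2D(r)\,dt,\qquad D(r)=\sum_{l\ge1}\sigma_l^2(1-\cos lr).$$

All identities in this section come from applying Itô's formula along characteristics and integrating over initial points. The stochastic integrands are bounded, which justifies the stochastic Fubini theorem.

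In particular, along a line $\eta(t)=\eta_*+k(T-t)$,

$$
\begin{aligned}
d\big(\hat f(t;k,\eta(t))\big)&=\Big(-\frac\kappa2\eta^2\hat f+i\eta\,\widehat{Ef}\Big)dt+i\eta\,dM,\\
d[M,\bar M]&=\frac12\sum_{l\ne0}\sigma_{|l|}^2\,|\hat f(t;k+l,\eta(t))|^2\,dt,
\end{aligned}\tag{3.1}
$$

where $M$ is a complex martingale. For $k=0$ the last expression equals $\langle\!\langle(\kappa-D(r))\cos\eta w\rangle\!\rangle\,dt$.

### 3.1. A normal form

For $k=0$ and small $\eta$, the nonlinear term in (3.1) is $O(|\eta|)$, while the heating term is only $O(\eta^2)$. The next lemma reverses this comparison.

**Lemma 1.** *For $|\eta|\le1$ there is an adapted process $z=\hat f(t;0,\eta)+O(\eta^2)$ such that*

$$dz=-\tfrac\kappa2\eta^2z\,dt+O(|\eta|^3)\,dt+i\eta\,dM+dM',\qquad d[M',\bar M']\lesssim\eta^6dt,$$

*where $M'$ is a martingale.*

*Proof.* Let $\Psi=\int_0^1e^{i\eta(\theta v+(1-\theta)v')}d\theta$, so that $e^{i\eta v}-e^{i\eta v'}=i\eta w\Psi$. Since $U'$ is odd,

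$$i\eta\,\widehat{Ef}(0,\eta)=-\frac{i\eta}2\langle\!\langle U'(r)(e^{i\eta v}-e^{i\eta v'})\rangle\!\rangle=\frac{\eta^2}2\langle\!\langle U'(r)\,w\,\Psi\rangle\!\rangle .$$

Set $z=\hat f(t;0,\eta)-\frac{\eta^2}2\langle\!\langle U(r)\Psi\rangle\!\rangle$. Because $dU(r)=U'(r)w\,dt$, the nonlinear term cancels exactly. Along characteristics, $\Psi$ has drift $O(|\eta|)$ and quadratic variation rate $O(\eta^2)$. This gives the stated remainders. ∎

### 3.2. Velocities separate

For $\lambda\ge1$ define the concentration

$$c_\lambda(t)=\Big\langle\!\Big\langle\frac{\lambda^2}{\lambda^2+w^2}\Big\rangle\!\Big\rangle .$$

**Lemma 2.** *Let $\tau\ge1$ and $\lambda=\tau^{1/20}$. For every interval $I\subset[0,\infty)$ of length at most $\tau$,*

$$\Big\|\int_Ic_\lambda\,dt\Big\|_{(p)}\lesssim\frac\tau\lambda .$$

*Proof.* By Lemma 1 and (3.1),

$$d|z|^2=-\eta^2\langle\!\langle D(r)\cos\eta w\rangle\!\rangle\,dt+O(|\eta|^3)\,dt+d(\text{martingale}).$$

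Let $s\in I$ and $b=\sup I$. Since $z$ and $D$ are bounded,

$$\Big|\mathbb E\Big[\int_s^b\langle\!\langle D(r)\cos\eta w\rangle\!\rangle\,dt\,\Big|\,\mathcal F_s\Big]\Big|\lesssim\min(\tau,\eta^{-2})+|\eta|\tau .$$

Integrate against $L(1-L|\eta|)_+\,d\eta$, with $L=\tau^{1/4}=\lambda^5$. The cosine transform of this weight is nonnegative, and it is bounded below on $|w|\le L$. Hence

$$\mathbb E\Big[\int_s^b\langle\!\langle D(r)\mathbf 1_{|w|\le L}\rangle\!\rangle\,dt\,\Big|\,\mathcal F_s\Big]\lesssim L\tau^{1/2}+\frac\tau L=2\tau\lambda^{-5}.$$

Fix $l_0$ with $\sigma_{l_0}\ne0$. Since $D\ge\sigma_{l_0}^2(1-\cos l_0r)$, the set $\{D\le\lambda^{-4}\}$ has measure $O(\lambda^{-2})$. As $f\le A$, pairs with $r$ in this set contribute $O(\lambda^{-2}\cdot\lambda)$ to $c_\lambda$. Pairs with $|w|>L$ contribute at most $\lambda^{-8}$. Thus

$$c_\lambda\lesssim\lambda^{-1}+\lambda^4\langle\!\langle D(r)\mathbf 1_{|w|\le L}\rangle\!\rangle .$$

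So $\mathbb E[\int_s^bc_\lambda\,dt\,|\,\mathcal F_s]\le C\tau/\lambda$ for every $s\in I$. Expand the $j$-th power of $\int_Ic_\lambda$ over ordered times and condition successively (Khasminskii's lemma). This gives $\mathbb E(\int_Ic_\lambda)^j\le j!\,(C\tau/\lambda)^j$. ∎

### 3.3. Separated velocities produce phase mixing

**Lemma 3.** *Let $k,l\in\mathbb Z$ with $l\ne0$, let $\eta(t)=\eta_*+k(T-t)$, and let $\lambda\ge1$. For a deterministic $C^1$ function $\alpha\ge0$ on $[0,T]$, put*

$$S=\sup\alpha+\int_0^T\big(|\alpha'|+(1+\eta^2)\alpha\big)\,dt .$$

*Then, uniformly in all these parameters,*

$$\Big\|\int_0^T\alpha\,|\hat f(t;k+l,\eta(t))|^2dt\Big\|_{(p)}\le\Big\|\int_0^T\alpha\,c_\lambda\,dt\Big\|_{(p)}+\frac{CS}\lambda .$$

*Proof.* We have $|\hat f(t;k+l,\eta(t))|^2=\langle\!\langle e^{i\Theta}\rangle\!\rangle$, where $\Theta=(k+l)r+\eta(t)w$. Along characteristics, $d\Theta=lw\,dt+\eta\,dw$.

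Let $\psi(w)=w/(il(\lambda^2+w^2))$. Then $|\psi|+|\psi'|+|\psi''|\lesssim1/\lambda$, and Itô's formula gives

$$d\langle\!\langle\psi e^{i\Theta}\rangle\!\rangle=\Big\langle\!\Big\langle\Big(1-\frac{\lambda^2}{\lambda^2+w^2}\Big)e^{i\Theta}\Big\rangle\!\Big\rangle dt+O\Big(\frac{1+\eta^2}\lambda\Big)dt+dM''.$$

The martingale $M''$ has quadratic variation rate $O((1+\eta^2)/\lambda^2)$.

Multiply by $\alpha$ and integrate by parts in time. The boundary and error terms are $O(S/\lambda)$. The stochastic integral has quadratic variation $O(S^2/\lambda^2)$, so the Burkholder–Davis–Gundy (BDG) inequality finishes the proof. ∎

### 3.4. The Gaussian law

**Lemma 4.** *For $|\eta|\le1$ and $T\ge1$,*

$$\big\|\hat f(T;0,\eta)-e^{-\kappa\eta^2T/2}\big\|_{(p)}\lesssim|\eta|^{1/20},\qquad\|\Delta(T)\|_{(p)}\lesssim T^{-1/42}.\tag{3.2}$$

*Proof.* Let $\eta\neq0$. Apply Duhamel's formula to Lemma 1, noting that $z(0)=1+O(|\eta|)$. Up to an error $O(|\eta|)$ in $L^p(\Omega)$,

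$$\hat f(T;0,\eta)-e^{-\kappa\eta^2T/2}=i\eta\int_0^Te^{-\kappa\eta^2(T-t)/2}\,dM .$$

We estimate the quadratic variation by (3.1) and Lemma 3, with $k=0$ and

$$\alpha=\eta^2e^{-\kappa\eta^2(T-t)},\qquad\tau=\eta^{-2},\qquad\lambda=\tau^{1/20}.$$

Here $S\lesssim1$. Cut $[0,T]$ into intervals of length at most $\tau$, working backwards from $T$. Lemma 2 gives

$$\Big\|\int_0^T\alpha\,c_\lambda\,dt\Big\|_{(p)}\lesssim\sum_{j\ge0}e^{-\kappa j}\lambda^{-1}.$$

So the quadratic variation is $O(|\eta|^{1/10})$ in every $L^p(\Omega)$. BDG gives the first bound.

Esseen's smoothing inequality gives, for $0<\eta_0\le1$,

$$\Delta(T)\lesssim\int_{|\eta|\le\eta_0}\frac{|\hat f(T;0,\eta)-e^{-\kappa\eta^2T/2}|}{|\eta|}\,d\eta+\frac1{\eta_0\sqrt T}.$$

Hence $\|\Delta(T)\|_{(p)}\lesssim\eta_0^{1/20}+\eta_0^{-1}T^{-1/2}$. Take $\eta_0=T^{-10/21}$. ∎

### 3.5. Decay of the field

The field has mean zero and is, up to sign, a primitive of $\rho-1$. The Erdős–Turán inequality for the probability density $\rho$ therefore gives, for every integer $K\ge1$,

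$$\|E(t)\|_\infty\lesssim\frac1K+\sum_{l=1}^K\frac{|\hat f(t;l,0)|}l.\tag{3.3}$$

**Lemma 5.** *For $T\ge2$, $1\le|k|\le T^{1/4}$ and $|\eta_*|\le1$,*

$$\|\hat f(T;k,\eta_*)\|_{(p)}\lesssim T^{-1/84}\log T,\qquad\big\|\,\|E(T)\|_\infty\big\|_{(p)}\lesssim T^{-1/84}\log^2T .$$

*Proof.* Take $\lambda=T^{1/4}$ and $K=\lfloor T^{1/4}\rfloor$. The function $v\mapsto\lambda^2/(\lambda^2+(v-v')^2)$ has total variation $2$ and integral $\pi\lambda$. Comparing the velocity marginal with the Gaussian, we get $c_\lambda(t)\le2\Delta(t)+C\lambda/\sqrt t$. Thus

$$\|c_\lambda(t)\|_{(p)}\lesssim T^{-1/42}\qquad(T/2\le t\le T).\tag{3.4}$$

Define

$$G(t)=\exp\Big(-\frac\kappa2\int_t^T\eta(s)^2ds\Big),\qquad G_1(t)=e^{-\kappa(T-t)^3/24}.$$

Then $G\le e^{-\kappa k^2(T-t)^3/24}\le G_1$ and $|\eta(t)|\le1+|k|(T-t)$. Consequently $\eta^2G$ and $G_1$ have integrals $O(1)$ over $[0,T]$, and $O(e^{-cT})$ over $[0,T/2]$.

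Apply Lemma 3 along the line $k=\eta_*=0$, with $\alpha=G_1$. By (3.4),

$$\Big\|\int_0^TG_1|\hat f(t;l,0)|^2dt\Big\|_{(p)}\lesssim T^{-1/42}\qquad\text{uniformly in }l\ne0 .$$

By (3.3) and Minkowski's inequality,

$$\Big\|\Big(\int_0^TG_1\|E\|_\infty^2\,dt\Big)^{1/2}\Big\|_{(p)}\lesssim T^{-1/84}\log T.\tag{3.5}$$

Now integrate (3.1):

$$\hat f(T;k,\eta_*)=G(0)\hat f(0;k,\eta(0))+\int_0^Ti\eta G\,\widehat{Ef}\,dt+\int_0^Ti\eta G\,dM.\tag{3.6}$$

The first term is exponentially small. Since $|\widehat{Ef}|\le\|E\|_\infty$, the second is controlled by the Cauchy–Schwarz inequality and (3.5).

For the third, use Lemma 3 with $\alpha=\eta^2G^2$. Here $\alpha'=(-2k\eta+\kappa\eta^4)G^2$, and the bounds on $G$ and $\eta$ give $S\lesssim|k|^{2/3}$. So $S/\lambda\lesssim T^{-1/12}$. By (3.4) and BDG, the third term is $O(T^{-1/84})$ in $L^p(\Omega)$.

This proves the first estimate. The second follows from it and (3.3). ∎

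### 3.6. Proof of Theorem B(ii) and (iii)

For dyadic $T\ge2$, cover $[T,2T]$ by a grid $(t_j)$ of mesh $T^{-2}$. Each velocity path is a Brownian motion of variance $\kappa t$ plus a bounded drift. Hence

$$R_j=\iint\sup_{t\in[t_j,t_{j+1}]}\big(|X_t-X_{t_j}|+|V_t-V_{t_j}|\big)f_0\,dx\,dv$$

satisfies $\|R_j\|_{(p)}\lesssim1/T$. For $t\in[t_j,t_{j+1}]$,

$$|\hat f(t;k,\eta)-\hat f(t_j;k,\eta)|\le(|k|+|\eta|)R_j,\qquad\Delta(t)\le\Delta(t_j)+R_j+CT^{-1/2}.$$

The second inequality holds because the particles whose velocity changes by more than $1$ have mass at most $R_j$.

Taking a maximum over the $O(T^3)$ grid points costs a factor $O(T^{3/p})$ in $L^p(\Omega)$. So Lemmas 4 and 5, with (3.3), give

$$\Big\|\sup_{[T,2T]}\|E\|_\infty\Big\|_{(p)}\lesssim T^{\frac3p-\frac1{84}}\log^2T,\qquad\Big\|\sup_{[T,2T]}\Delta\Big\|_{(p)}\lesssim T^{\frac3p-\frac1{42}}.$$

Take $p$ large, multiply by $T^{1/100}$ and $T^{1/50}$ respectively, and sum over dyadic $T$. Since $E$ and $\Delta$ are bounded on $[1,2]$, this proves (ii).

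The same grid argument shows that, almost surely, $\hat f(t;k,\zeta/\sqrt t)\to0$ for all $k\ne0$ and all rational $\zeta$. Here we also use that replacing $\zeta/\sqrt t$ by $\zeta/\sqrt{t_j}$ costs at most $C|\zeta|T^{-7/2}\iint|v|f(t_j)$, and this moment is $O(T)$ in $L^p(\Omega)$.

Since $\Delta(t)\to0$, the rescaled measures in (iii) are tight and their velocity marginals converge to $N(0,\kappa)$. All nonzero spatial Fourier modes of any limit point vanish. This proves (iii). ∎

## 4. The sharp rate

Write $\xi=(k,\eta)$ and $\gamma(\xi)=|\xi|^2\langle\xi\rangle^{-3}$. Without the self-consistent field, $\mathbb E|\hat f|^2$ would evolve by the adjoint of

$$\mathcal Ag=-k\,\partial_\eta g+\frac{\eta^2}2\sum_{l\ge1}\sigma_l^2\big(g(k+l,\eta)+g(k-l,\eta)-2g(k,\eta)\big).$$

We construct a strict supersolution with a jump across $\eta=0$. The jump will produce dissipation of the density.

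### 4.1. The weight

**Lemma 6.** *There is a function $g$ on $\mathbb R\times(\mathbb R\setminus\{0\})$, of class $C^1$ up to $\eta=0$ from each side, such that*

$$g\asymp\langle\xi\rangle^{-1},\qquad|\nabla g|\lesssim\langle\xi\rangle^{-2},\qquad\mathcal Ag\le-c\gamma,$$

*and $k\,\big(g(k,0+)-g(k,0-)\big)\ge c$ for every integer $k\ne0$, where $c>0$.*

*Proof.* Let $L_0=-k\partial_\eta+a(\eta\partial_k)^2$, where $a=\frac12\sum_l l^2\sigma_l^2$.

*A homogeneous eigenfunction.* Use polar coordinates $\xi=|\xi|(\cos\theta,\sin\theta)$. On functions $|\xi|^{-1}\varphi(\theta)$, the operators $k\partial_\eta$ and $-\eta\partial_k$ act on $\varphi$ as

$$\mathsf X_0=\cos^2\theta\,\partial_\theta-\sin\theta\cos\theta,\qquad\mathsf X_1=\sin^2\theta\,\partial_\theta+\sin\theta\cos\theta .$$

Both are skew-symmetric in $L^2(d\theta)$.

The operator $L_0$ generates the linear SDE $dk=\sqrt{2a}\,\eta\,dB$, $d\eta=-k\,dt$. We use a standard fact about linear SDEs [18]. If the induced vector fields on projective space satisfy Hörmander's condition, then the generator has a strictly positive eigenfunction, smooth off the origin, of each degree of homogeneity.

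Here the induced fields are multiples of $\cos^2\theta\,\partial_\theta$ (drift) and $\sin^2\theta\,\partial_\theta$ (noise). They span the tangent space everywhere. The parabolic form of the condition also holds, since the second bracket of the noise field with the drift is nonzero where $\sin\theta=0$.

We obtain $h=|\xi|^{-1}\varphi(\theta)$, with $\varphi$ smooth and positive, such that $L_0h=-\mu h$. By skew-symmetry,

$$\mu\|\varphi\|_2^2=a\|\mathsf X_1\varphi\|_2^2 .$$

If $\mathsf X_1\varphi=0$, then $\varphi=\mathrm{const}/\sin\theta$ on $(0,\pi)$, which is unbounded. So $\mu>0$.

*Regularization at the origin.* Put $g_0=(1+h^{-4})^{-1/4}$. The function $h^{-4}$ is homogeneous of degree $4$ and smooth off the origin. Hence $g_0\in C^3(\mathbb R^2)$, $g_0\asymp\langle\xi\rangle^{-1}$, and $|\nabla^jg_0|\lesssim\langle\xi\rangle^{-1-j}$ for $j\le3$. Since $g_0$ is a concave increasing function of $h$,

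$$L_0g_0\le-\mu h(1+h^4)^{-5/4}\le-c|\xi|^4\langle\xi\rangle^{-5}.$$

Let $\chi\in C_c^\infty(\mathbb R^2)$ equal $1$ near the origin, and define

$$g_1=g_0-\varepsilon_1\chi(\xi)(k^2-k\eta)+\varepsilon_2\,\mathrm{sgn}(\eta)\,k\langle\xi\rangle^{-2}.$$

We have $L_0(k^2-k\eta)=k^2+2a\eta^2$ and $|L_0(k\langle\xi\rangle^{-2})|\lesssim\gamma$. Choose $\varepsilon_1>0$ small, and then $\varepsilon_2>0$ much smaller. Then on $\{\eta\ne0\}$ we have $L_0g_1\le-c\gamma$, and $g_1$ obeys the same size and derivative bounds as $g_0$.

*Passage to the difference operator.* Set $g(\xi)=g_1(\xi/R)$ with $R\ge1$. The operator $L_0$ commutes with dilations, so $L_0g\le-c\gamma(\xi/R)$. Taylor's formula in $k$ and Peetre's inequality give

$$|(\mathcal A-L_0)g|\lesssim\eta^2R^{-3}\langle\xi/R\rangle^{-4}\sum_l\sigma_l^2l^7\lesssim R^{-1}\gamma(\xi/R).$$

Fix $R$ large. Then $\mathcal Ag\le-c\gamma$. Finally,

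$$k\,\big(g(k,0+)-g(k,0-)\big)=\frac{2\varepsilon_2Rk^2}{R^2+k^2},$$

which is bounded below for $|k|\ge1$. ∎

### 4.2. The Lyapunov functional

Define

$$\mathcal Q=\sum_k\int g\,|\hat f|^2\,d\eta,\qquad\mathcal D=\|\rho-1\|_2^2+\sum_k\int\gamma\,|\hat f|^2\,d\eta .$$

For a real function $F(x)=\sum_lF_le^{ilx}$, put

$$\mathcal N[F]=2\,\mathrm{Re}\sum_k\int i\eta\,g\,\widehat{Ff}\;\overline{\hat f}\,d\eta .$$

Since $g$ and $\eta g$ are bounded, Plancherel's theorem gives

$$\mathcal Q\lesssim1,\qquad|\mathcal N[F]|\lesssim\|Ff\|_2\lesssim\|F\|_\infty.\tag{4.1}$$

At fixed $(k,\eta)$, equation (3.1) holds with the additional drift $k\partial_\eta\hat f$. Apply Itô's formula to $\mathcal Q$ and integrate by parts on each half-line in $\eta$. All sums converge because $f\in C_tH^4_{16}$. We obtain

$$d\mathcal Q=\Big(\sum_k\int(\mathcal Ag)|\hat f|^2d\eta-\sum_kk\big(g(k,0+)-g(k,0-)\big)|\hat f(k,0)|^2+\mathcal N[E]\Big)dt+d\mathcal M .$$

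The integrands of $\mathcal M$ are $\sigma_l\mathcal N[\cos lx]$ and $\sigma_l\mathcal N[\sin lx]$. By (4.1), $\mathcal M$ is a true martingale. Since $\sum_{k\ne0}|\hat f(k,0)|^2=\|\rho-1\|_2^2$, Lemma 6 gives

$$d\mathcal Q\le\big(-c\,\mathcal D+\mathcal N[E]\big)dt+d\mathcal M.\tag{4.2}$$

**Lemma 7.** $\ |\mathcal N[E]|\lesssim\|E\|_\infty^{1/7}\,\mathcal D$.

*Proof.* Using $F_{-l}=\overline{F_l}$, we write $\mathcal N$ as a commutator:

$$\mathcal N[F]=\sum_{k,l}\int i\eta\,\big(g(\xi)-g(\xi')\big)F_l\,\hat f(\xi')\,\overline{\hat f(\xi)}\,d\eta,\qquad\xi'=(k+l,\eta).$$

We have

$$|g(\xi)-g(\xi')|\lesssim\frac{|l|}{\langle\xi\rangle\langle\xi'\rangle}.$$

If $|l|\le\frac12\max(\langle\xi\rangle,\langle\xi'\rangle)$, this follows from the gradient bound. Otherwise it follows from $g\lesssim\langle\xi\rangle^{-1}$.

For $l\ne0$ we also have

$$|\eta|\lesssim\frac{|\xi|}{\langle\xi\rangle^{1/2}}\cdot\frac{|\xi'|}{\langle\xi'\rangle^{1/2}}.$$

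Indeed, if $|\eta|\ge1$, each factor is $\gtrsim|\eta|^{1/2}$. If $|\eta|<1$, one of the integers $k$, $k+l$ is nonzero, so one factor is $\gtrsim1$ and the other is $\gtrsim|\eta|$.

Together these give $|\eta|\,|g(\xi)-g(\xi')|\lesssim|l|\sqrt{\gamma(\xi)\gamma(\xi')}$. By the Cauchy–Schwarz inequality,

$$|\mathcal N[F]|\lesssim\mathcal D\sum_l|l|\,|F_l|.\tag{4.3}$$

Suppose first that $\mathcal D\le1$; note that $\mathcal D>0$ because $f\neq0$. Split $E=E_{\le}+E_{>}$ at frequency $K=\lceil\mathcal D^{-2/3}\rceil$. Since $\sum_l l^2|E_l|^2=\|\rho-1\|_2^2\le\mathcal D$, (4.3) gives

$$|\mathcal N[E_\le]|\lesssim K^{1/2}\mathcal D^{3/2}\lesssim\mathcal D^{7/6}.$$

For the high frequencies, $\|E_>\|_2\le K^{-1}\mathcal D^{1/2}$ and $\|E_>\|_\infty\lesssim K^{-1/2}\mathcal D^{1/2}$. Using $f^2\le Af$,

$$\|E_>f\|_2^2\le A\int\rho\,E_>^2\,dx\lesssim\|E_>\|_2^2+\|\rho-1\|_2\|E_>\|_2\|E_>\|_\infty\lesssim\mathcal D^{7/3}.$$

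By (4.1), $|\mathcal N[E_>]|\lesssim\mathcal D^{7/6}$ as well.

So $|\mathcal N[E]|\lesssim\mathcal D^{7/6}$. This also holds when $\mathcal D>1$, because $|\mathcal N[E]|\lesssim\|E\|_\infty\lesssim1$. The weighted geometric mean of the bounds $\mathcal D^{7/6}$ and $\|E\|_\infty$, with weights $6/7$ and $1/7$, gives the lemma. ∎

### 4.3. Proof of Theorem B(i)

*Upper bound.* By (4.1), (4.2) and Lemma 7, there is $\varepsilon_*>0$ such that

$$d\mathcal Q\le\big(-c\,\mathcal D+C\,\mathbf 1_{\{\|E\|_\infty>\varepsilon_*\}}\big)dt+d\mathcal M .$$

Lemma 5 with large $p$ gives $\mathbb P(\|E(t)\|_\infty>\varepsilon_*)\lesssim t^{-3}$. So $y=\mathbb E\mathcal Q$ satisfies

$$y'\le-c\,\mathbb E\mathcal D+Ct^{-3}\qquad(t\ge1).\tag{4.4}$$

Let $0<\delta\le1$. The region $|\xi|<\delta$ contains only the mode $k=0$, and $|\hat f|\le1$ there. Outside it, $g\lesssim\delta^{-2}\gamma$. Hence $\mathcal Q\lesssim\delta+\delta^{-2}\mathcal D$. Together with $\mathcal Q\lesssim1$, this gives the Nash inequality $\mathcal Q^3\lesssim\mathcal D$.

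By Jensen's inequality, $y'\le-cy^3+Ct^{-3}$. Comparison with $Bt^{-1/2}$, for large $B$, gives $y\lesssim t^{-1/2}$. Integrating (4.4) from $T$ to infinity,

$$\mathbb E\int_T^\infty\|E\|_\infty^2\,dt\lesssim\mathbb E\int_T^\infty\|\rho-1\|_2^2\,dt\le\mathbb E\int_T^\infty\mathcal D\,dt\lesssim T^{-1/2}.$$

*Lower bound.* Take $l_0$ with $\sigma_{l_0}\ne0$. Use (3.6) on $[T-1,T]$ in place of $[0,T]$, with $k=l_0$ and $\eta_*=0$. On this interval $G\asymp1$.

The initial term is $\mathcal F_{T-1}$-measurable, so it is orthogonal to the stochastic integral. Also $|\hat f(T;l_0,0)|\le l_0\|E(T)\|_\infty$ and $|\widehat{Ef}|\le\|E\|_\infty$. Keeping only the term $l=-l_0$ of the quadratic variation in (3.1), we get

$$\int_0^1s^2\,\mathbb E|\hat f(T-s;0,l_0s)|^2\,ds\lesssim\mathbb E\|E(T)\|_\infty^2+\int_{T-1}^T\mathbb E\|E\|_\infty^2\,dt .$$

By (3.2), there is $T_0$ such that $\mathbb E|\hat f(T-s;0,l_0s)|^2\ge c$ whenever $T\ge T_0$ and $l_0s\le T^{-1/2}$. So the left side is $\gtrsim T^{-3/2}$ for $T\geq T_0$. Integrating in $T$ gives

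$$\mathbb E\int_T^\infty\|E\|_\infty^2\,dt\gtrsim T^{-1/2}\qquad(T\ge T_0).$$

The left side is nonincreasing in $T$, so the bound extends to all $T\ge1$ with a smaller constant. This completes the proof of Theorem B. ∎
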